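\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}

\def\bC{\mathbb C} \def\bR{\mathbb R} \def\bQ{\mathbb Q}
\def\bP{\mathbb P} \def\bF{\mathbb F} \def\bi{\mathbf{i}}
\def\fg{\mathfrak g} \def\fh{\mathfrak h} \def\ft{\mathfrak t}
\def\fz{\mathfrak z} \def\fc{\mathfrak c} \def\fm{\mathfrak m}
\def\cE{\mathcal E} \def\cF{\mathcal F} \def\cT{\mathcal T}
\def\ttT{\mathtt T} \def\e{\varepsilon}
\def\tAd{\mathrm{Ad}} \def\tad{\mathrm{ad}} \def\tOb{\mathrm{Ob}}
\def\tSL{\mathrm{SL}} \def\tSU{\mathrm{SU}}
\def\tvol{\mathrm{vol}} \def\tarea{\mathrm{area}}
\def\half{\tfrac12}
\def\dfn{\stackrel{\hbox{\tiny{dfn}}}{=}}

\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[equation]{Definition}
\newtheorem{example}[equation]{Example}
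\newtheorem{remark}[equation]{Remark}

\begin{document}
\title[Prescribing period maps]{Global variations of Hodge structure with prescribed local behavior}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We show that, over curves, Griffiths transversality is the only local constraint on a global variation of real Hodge structure. In every Hodge domain, (1) each horizontal disc is a limit of period maps on finite \'etale covers of any one compact hyperbolic curve; and (2) each finite jet of a horizontal curve is the jet of such a period map. When the horizontal directions generate the Lie algebra, (3) each immersed jet is realized, up to the action of the complex group, by a period map with faithful, discrete and Zariski dense monodromy. The period maps in (3) are obtained by deforming the one-dimensional Schubert variations of Hodge structure.
\end{abstract}
\maketitle
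\setcounter{tocdepth}{1}

\section{Introduction}

The period map of a variation of Hodge structure (VHS) is a holomorphic map to a period domain, or more generally to a Hodge domain $D=G/H$, that is subject to two conditions. The first is local: the map is horizontal; that is, it solves the infinitesimal period relation (IPR). The second is global: it is defined on the universal cover of an algebraic variety, and is equivariant for a monodromy representation. Local solutions of the IPR depend on arbitrary functions. The global solutions on a given variety have finitely many moduli, and obey the theorem of the fixed part \cite{Gr}. The study of the IPR as a differential system \cite{CGG, Ro} draws conclusions about the second class of maps from the first. One would like to know how much is lost in doing so. \emph{Which local solutions of the IPR come from global variations of Hodge structure? Do period maps satisfy any further differential equations or inequalities?}

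We answer these questions for variations of real Hodge structure over curves, in every Hodge domain. The first main result, Theorem \ref{T:dense}, is an approximation theorem of Runge type. Fix any compact curve $C$ of genus at least two, uniformized by the unit disc $\Delta$. Then \emph{the period maps on the finite \'etale covers of $C$ are dense in the space of all horizontal maps $\Delta\to D$.} The theorem also allows one to prescribe a jet, and has the following consequences.
\begin{enumerate}
\item[(i)] Every finite jet of a horizontal curve in $D$ is the jet of a period map on a compact curve (Corollary \ref{C:jets}).
\item[(ii)] A closed pointwise condition on the jets of period maps of compact curves, even one involving the Poincar\'e metric of the base, holds universally only if it holds for every horizontal disc.
\end{enumerate}

That theorem gives no control on the discreteness of the monodromy group $\Gamma$, which is needed in order to have a period map $S\to\Gamma\backslash D$ in the usual sense. The second main result, Theorem \ref{T:disc}, supplies it. Suppose that the IPR is bracket--generating and that $G$ has no compact factor. Then \emph{every finite jet of an immersed horizontal curve in the compact dual $\check D$ is, up to the action of $G_\bC$, the jet of a period map on a compact curve with faithful, discrete and Zariski dense monodromy.} In particular, such period maps exist for all Hodge numbers without gaps, and they satisfy no analytic differential equation beyond the IPR (Corollary \ref{C:disc}). This is a converse to Robles's reduction theorem \cite[Proposition 3.10]{Ro}. The proof starts from the one-dimensional Schubert VHS of \cite{Ro}. Every immersed horizontal curve degenerates to one of them, and we show that each of them can be deformed globally in all directions.

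Two limitations should be stated. The variations constructed here are real; we make no claim that they preserve a lattice, and the questions above remain open for integral variations. Also, the restriction to curves is essential in Theorem \ref{T:dense} (Example \ref{eg:dim2}).

\smallskip

The work of Hitchin \cite{Hi} and Simpson \cite{Si} produces real VHS on a compact curve from stable systems of Hodge bundles. The period map is then the solution of a global nonlinear equation, and neither its jets nor the discreteness of its monodromy can be read from the holomorphic data. Discreteness has been established for a number of particular groups and Hodge types. The results closest to Theorem \ref{T:disc} are those of Bronstein \cite{Br1, Br2}, who constructs nearly geodesic VHS in large genus for $\mathrm{SO}(4,1)$ and $\mathrm{PU}(2,1)$, following work of Loftin--McIntosh \cite{LM}. See also Filip \cite{Fi} for the Hodge numbers $(1,1,1,1)$, and Bronstein--Davalo--Li \cite{BDL} for Anosov deformations of a minimal $\tSL_2$ by means of cyclic Higgs bundles.

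Theorem \ref{T:dense} may be regarded as a nonlinear analog of Kazhdan's theorem \cite{Ka} that holomorphic forms on a tower of covers approximate the square integrable forms on $\Delta$. The method is borrowed from gauge theory. The idea of cancelling a finite-dimensional obstruction by grafting in additional local solutions is due to Taubes \cite{Tau}, and Donaldson \cite{Do} proved a Runge theorem for instantons.

\tableofcontents

Three observations drive the proofs. A horizontal disc that extends past the unit circle decays fast enough, in the hyperbolic metric, to be cut off with a small $L^2$ error (Section \ref{S:mod}). On a family of expanding covers (Section \ref{S:exp}), the K\"ahler identities allow the error to be corrected uniformly, modulo an obstruction in an abelian Lie algebra (Section \ref{S:af}). That obstruction expresses the integrality of the degrees of the Hodge bundles, and it can be cancelled because the roots of the IPR span the dual of the Cartan subalgebra.

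The assumption \eqref{E:gen} is in force throughout. Examples are collected in Appendix \ref{A:egs}, and the two analytic estimates are proved in Appendix \ref{A:pf}.

\section{Preliminaries}

Section \ref{S:HD} fixes notation. In Sections \ref{S:HC} and \ref{S:jets} period maps and their jets are expressed in terms of connections. Section \ref{S:exp} provides the covers on which the constructions take place.

\subsection{Hodge domains} \label{S:HD}

We follow \cite{GGK, Ro}. Let $G_\bC$ be a connected complex semisimple group, and $G\subset G_\bC$ a connected real form with a compact Cartan subgroup $T$. A Hodge domain is determined by a grading element $\ttT\in\bi\ft$. Its eigenspaces $\fg_\ell\subset\fg_\bC$ have integer eigenvalues $\ell$, satisfy $\overline{\fg_\ell}=\fg_{-\ell}$, and are polarized by the Killing form $B$. That is,
\begin{equation} \label{E:pol}
  \langle x,y\rangle \ \dfn \ -(-1)^\ell B(x,\bar y)\,,\qquad x,y\in\fg_\ell\,,
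\end{equation}
is positive definite. We declare the $\fg_\ell$ to be mutually orthogonal. The centralizer $H\subset G$ of $\ttT$ is compact and connected, with $\fh_\bC=\fg_0$. Let $\fz\subset\ft$ be the center of $\fh$, and $P\subset G_\bC$ the parabolic subgroup with Lie algebra $\fg_{\ge0}$. Then
$$
  D \ = \ G/H \ \subset \ \check D \ = \ G_\bC/P\,,
$$
and the IPR is the homogeneous subbundle $\cT_1$ of the holomorphic tangent bundle whose fibre at the base point $o$ is $\fg_{-1}$. A \emph{horizontal} map is a holomorphic map tangent to $\cT_1$. Simple roots are chosen to be non-negative on $\ttT$, and $\fg^\gamma$ denotes the root space of a root $\gamma$.

By \cite[Proposition 3.10]{Ro}, a connected horizontal submanifold through $o$ lies in the orbit of the semisimple subgroup generated by $\fg_{\pm1}$, and this orbit is again a Hodge domain. So nothing is lost when we
\begin{equation} \label{E:gen}
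  \hbox{\emph{assume that $\fg_{-1}\oplus\fg_1$ generates $\fg_\bC$.}}
\end{equation}
Equivalently, the IPR is bracket--generating and $G$ has no compact factor. It follows that
\begin{equation} \label{E:span}
  \hbox{\emph{the roots of $\fg_{-1}$ span $\ft_\bC^*$.}}
\end{equation}
We will use this together with the identity
\begin{equation} \label{E:dual}
  B(c,[x,\bar x]) \ = \ \gamma(c)\,B(x,\bar x) \ = \ \pm\gamma(c)\,|x|^2\,,
  \qquad c\in\ft\,,\ x\in\fg^\gamma\,,
\end{equation}
in which the sign depends only on $\gamma$.

A root $\gamma$ of $\fg_{-1}$ is noncompact. It determines a homomorphism $\tSU(1,1)\to G$ and an equivariant horizontal map
$$
  j_\gamma:\Delta\to D\,,\qquad j_\gamma(z)=\exp(ze_\gamma)\cdot o\,,
$$
for a suitably normalized $e_\gamma\in\fg^\gamma$.

\begin{definition}
Let $S=\Pi\backslash\Delta$ be a compact Riemann surface of genus at least two. A \emph{period map on $S$} is a horizontal map $\Phi:\Delta\to D$ together with a homomorphism $\rho:\Pi\to G$, the \emph{monodromy}, for which $\Phi$ is equivariant.
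\end{definition}

\noindent When $D$ is a period domain, this is a polarized variation of real Hodge structure on $S$. Zariski density always refers to $G_\bC$. Both $\Delta$ and $S$ carry the metric of curvature $-1$.

\subsection{Hodge connections} \label{S:HC}

Let $Q$ be a principal $H$--bundle on a Riemann surface, and write $Q(W)$ for the bundle associated with an $H$--module $W$. A \emph{Hodge connection} is a connection on $Q\times_HG$ of the form
$$
  \nabla \ = \ A+\theta+\bar\theta\,,
$$
where $A$ is a connection on $Q$ and $\theta$ is a $(1,0)$--form with values in $Q(\fg_{-1})$. Hodge connections form an affine space over the space $\cE$ of forms $a+\phi+\bar\phi$, with $a$ a real $1$--form valued in $Q(\fh)$ and $\phi$ a $(1,0)$--form valued in $Q(\fg_{-1})$. Since $[\theta,\theta]=0$ on a curve, the curvature
\begin{equation} \label{E:curv}
  \cF(\nabla) \ = \ (F_A+[\theta,\bar\theta])+d_A\theta+d_A\bar\theta
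\end{equation}
takes values in $Q(\fm)$, where
$$
  \fm \ \dfn \ \fg\cap(\fg_{-1}\oplus\fg_0\oplus\fg_1)\,.
$$
For $\alpha\in\cE$ we have
\begin{equation} \label{E:exp}
  \cF(\nabla+\alpha) \ = \ \cF(\nabla)+d_\nabla\alpha+\half[\alpha,\alpha]\,.
\end{equation}

A map $f:\Delta\to D$ with a lift $g:\Delta\to G$ is horizontal precisely when $d+g^{-1}dg$ is a Hodge connection. Therefore a flat Hodge connection on $S=\Pi\backslash\Delta$, together with a frame of $Q$ over the image of $0$, integrates to a period map on $S$ with $\Phi(0)=o$. For this it suffices that the connection be of class $C^1$.

\subsection{Jets} \label{S:jets}

Given a Hodge connection, a point, a holomorphic coordinate $z$ centered at the point, and a frame of $Q$ there, write $\theta=\theta_z\,dz$. Let $D_z$ be the covariant derivative of $A$ along $\partial/\partial z$, and set
$$
  J_k(\nabla) \ \dfn \ \big(\theta_z,\,D_z\theta_z,\,\ldots,\,D_z^{k-1}\theta_z\big)(0)
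  \ \in \ (\fg_{-1})^k\,.
$$
The entries are numbered $0,\ldots,k-1$. For a horizontal germ $f$ with $f(0)=o$, we define $J_k(f)$ by means of a lift with $g(0)=1$. We say that $f$ is \emph{horizontal on $\overline\Delta$} if it is a horizontal map from a neighborhood of the closed disc to $D$.

\begin{lemma} \label{L:jets}
\emph{(a)} Two horizontal germs at $o$ have the same $k$--jet if and only if they have the same $J_k$.

\emph{(b)} Let $f$ be horizontal on $\overline\Delta$, with $f(0)=o$ and $y_0=J_k(f)$. For $y$ near $y_0$ there are maps $f_y$, horizontal on $\overline\Delta$ and depending continuously on $y$ in $C^\infty(\overline\Delta)$, such that $f_y(0)=o$, $J_k(f_y)=y$ and $f_{y_0}=f$.
\end{lemma}

\begin{proof}
The section $\theta_z$ of $Q(\fg_{-1})=f^*\cT_1$ is $f'$, and $A$ is pulled back from the invariant connection on $G\to D$. So, in a holomorphic chart at $o$,
\begin{equation} \label{E:tri}
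  D_z^m\theta_z(0) \ = \ f^{(m+1)}(0) \,+\, \hbox{a polynomial in } f'(0),\ldots,f^{(m)}(0)\,.
\end{equation}
This gives (a).

Holomorphic principal bundles on a disc are trivial, so $f$ has a holomorphic lift $g$ to $G_\bC$ with $g(0)=1$. Given $X(z)=\sum_{m<k}z^mX_m$ with $X_m\in\fg_{-1}$, solve
$$
  g_X^{-1}dg_X \ = \ g^{-1}dg+X(z)\,dz\,,\qquad g_X(0)=1\,.
$$
The right-hand side takes values in $\fg_{\ge-1}$, so $g_X\cdot o$ is horizontal. It maps $\overline\Delta$ into $D$ when $X$ is small. Adding $Y$ to $X_m$ multiplies $g_X$ by $\exp\big(z^{m+1}Y/(m+1)+O(z^{m+2})\big)$. By \eqref{E:tri}, the $m$--th entry of $J_k(g_X\cdot o)$ is $m!\,X_m$ plus a continuous function of $X_0,\ldots,X_{m-1}$. Hence $X\mapsto J_k(g_X\cdot o)$ is a homeomorphism, and (b) follows.
\end{proof}

The next lemma is a form of the theorem of the fixed part.

\begin{lemma} \label{L:zar}
Let $\nabla$ be a flat Hodge connection on a compact Riemann surface. If at some point the entries of $J_k(\nabla)$ span $\fg_{-1}$, then the monodromy is Zariski dense.
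\end{lemma}

\begin{proof}
By Chevalley's theorem, the Zariski closure of the monodromy is the stabilizer of a line in a $G_\bC$--module $W$. Give $W$ a Hermitian metric invariant under the compact real form determined by \eqref{E:pol}. Then $H$ acts unitarily, and the conjugate of $\theta_z$ acts as the adjoint $\theta_z^*$. The line defines a flat line subbundle of $Q(W)$. A nonzero local flat section $w$ of this subbundle satisfies $D_zw=-\theta_zw$ and $D_{\bar z}w=-\theta_z^*w$. Since $D_{\bar z}\theta_z=0$, we obtain
$$
  \partial_z\partial_{\bar z}\log|w|^2 \ = \
  \frac{2\,(|\theta_zw|^2+|\theta_z^*w|^2)\,|w|^2-4\,|\langle\theta_zw,w\rangle|^2}{|w|^4}
  \ \ge \ 0\,.
$$
A flat line bundle has degree zero, so equality holds everywhere. Thus $w$ is an eigenvector of the nilpotent operators $\theta_z$ and $\theta_z^*$, and is killed by both. Then $d_Aw=0$. Differentiating, we find that the $D_z^m\theta_z$ and their conjugates kill $w$. By \eqref{E:gen}, the line is fixed by $G_\bC$.
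\end{proof}

\subsection{Expanding covers} \label{S:exp}

Let $\lambda_1$ denote the first nonzero eigenvalue of the Laplacian on functions.

\begin{proposition} \label{P:exp}
Let $C=\Pi\backslash\Delta$ be compact, and let $F$ be a finite group. There exist $\lambda>0$, finite \'etale covers $S_n\to C$, and connected \'etale Galois covers $S_n'\to S_n$ with group $F$, such that $\lambda_1(S_n')\ge\lambda$ and the injectivity radius of $S_n$ tends to infinity.
\end{proposition}

\begin{proof}
There are cocompact lattices of $\tSL_2\bR$ contained in $\tSL_2\bQ$ \cite{Tak}, and any two closed hyperbolic surfaces have homeomorphic finite covers. So $\Pi$ has a subgroup $\Pi_0$ of finite index that is isomorphic to a Zariski dense subgroup of $\tSL_2\bQ$. Taking its genus large, we may assume that $\Pi_0$ surjects onto $F$. Let $\Pi'$ be the kernel.

A finitely generated, Zariski dense subgroup of $\tSL_2\bQ$ surjects onto $\tSL_2\bF_p$ for all large primes $p$ \cite{MVW}, and the Cayley graphs of these quotients, with respect to a fixed generating set, are expanders \cite[Theorem 1]{SV}. This applies to $\Pi'$. Let $\Pi_p$ be the kernel of $\Pi_0\to\tSL_2\bF_p$, and set $\Pi_p'=\Pi'\cap\Pi_p$. Then $\Pi_0=\Pi'\,\Pi_p$, so $\Pi_p/\Pi_p'\simeq F$.

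Finite Galois covers of a fixed compact manifold have $\lambda_1$ bounded away from zero when their Cayley graphs are expanders \cite{Bro}. So this holds for the surfaces $\Pi_p'\backslash\Delta$. Finally, $\Pi_0$ has only finitely many conjugacy classes with translation length below a given bound, and a nontrivial element is nontrivial modulo every large $p$. So the injectivity radius of $\Pi_p\backslash\Delta$ tends to infinity.
\end{proof}

Note that $\lambda_1(S_n)\ge\lambda$ as well. For $n$ large, $S_n$ contains any prescribed number of disjoint embedded balls of any prescribed radius, the first of them centered at the image of $0\in\Delta$, and these balls occupy an arbitrarily small fraction of the area. The following lemma shows that a spectral gap survives arbitrary changes on such a set. Here and below, $\|\cdot\|$ is the $L^2$ norm.

\begin{lemma} \label{L:poin}
There is a constant $K$, depending only on $\lambda$, with the following property. Let $\Omega\subset S_n$ be a closed set whose $1$--neighborhood $\Omega^+$ has area at most $\tarea(S_n)/K$. Let $W$ be an orthogonal $F$--module without nonzero invariants. Let $(E,d_A)$ be a Euclidean vector bundle with metric connection on $S_n$ that is isomorphic, outside $\Omega$, to the flat bundle $S_n'\times_FW$. Then $\|\xi\|\le K\|d_A\xi\|$ for all sections $\xi$ of $E$.
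\end{lemma}

\begin{proof}
Let $m$ be the mean of $|\xi|$, so that $m^2\,\tarea(S_n)\le\|\xi\|^2$. Since $|d|\xi||\le|d_A\xi|$,
$$
  I \ \dfn \ \int_{\Omega^+}|\xi|^2 \ \le \ 2\,\big\||\xi|-m\big\|^2+2m^2\,\tarea(\Omega^+)
  \ \le \ \tfrac2\lambda\|d_A\xi\|^2+\tfrac2K\|\xi\|^2\,.
$$
Let $\chi=\min\{1,\mathrm{dist}(\cdot,\Omega)\}$. Then $\chi\xi$ is an $F$--equivariant function $S_n'\to W$. Its mean is $F$--invariant, hence zero. Thus $\lambda\|\chi\xi\|^2\le2\|d_A\xi\|^2+2I$. Substitute both bounds into $\|\xi\|^2\le\|\chi\xi\|^2+I$, and take $K$ large.
\end{proof}

\section{Approximation by period maps}

The first main result is stated in Section \ref{S:thm1}. Sections \ref{S:af} and \ref{S:mod} develop the gluing tools, which are used again in Section \ref{S:disc}. The proof is in Section \ref{S:pf1}.

\subsection{The approximation theorem} \label{S:thm1}

\begin{theorem} \label{T:dense}
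Let $C=\Pi\backslash\Delta$ be a compact Riemann surface of genus at least two, and let $f:\Delta\to D$ be horizontal.
\begin{enumerate}
\item[(a)] There are period maps $\Phi_n:\Delta\to D$ on finite \'etale covers of $C$, with Zariski dense monodromy, that converge to $f$ uniformly on compact sets.
\item[(b)] If $f$ is horizontal on $\overline\Delta$ and $k\ge1$, then the $\Phi_n$ may be chosen to have the same $k$--jet at $0$ as $f$.
\end{enumerate}
\end{theorem}

\noindent Applying (b) to $f(\e z)$, for small $\e$, yields the following.

\begin{corollary} \label{C:jets}
Every finite jet of a horizontal curve in $D$ is the jet, in a suitable local coordinate, of a period map on a finite \'etale cover of $C$.
\end{corollary}

\noindent By the reduction in Section \ref{S:HD}, both statements hold in an arbitrary Hodge domain once the words `Zariski dense' are omitted.

\subsection{Almost flat Hodge connections} \label{S:af}

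Let $S$ be a compact hyperbolic surface of injectivity radius at least $3$. Let $H'$ be either $H$ or $T$, and suppose that $Q$ is given a reduction to $H'$. Trivializations are always taken compatible with the reduction; connections need not be. Fix a subspace $\fc$ of the center of the Lie algebra of $H'$. Its elements define `constant' sections of $Q(\fm)$. A superscript $\fc$ denotes pointwise orthogonal projection to $\fc$. Set
$$
  \tOb(\nabla) \ \dfn \ \int_S\cF(\nabla)^\fc \ \in \ \fc\,.
$$

Fix $s\ge3$. A Hodge connection is \emph{$K$--bounded} if, over every ball of radius $2$, the bundle $Q$ has a trivialization in which $A$ and $\theta$ have $C^{s+2}$ norm at most $K$. Let $\|\cdot\|_s$ be the Sobolev norm formed from the $L^2$ norms of the covariant derivatives of order at most $s$. Working ball by ball, we have
\begin{equation} \label{E:sob}
  \|\alpha\|_{C^{s-1}} \ \lesssim \ \|\alpha\|_{s+1}
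  \quad\hbox{and}\quad
  \|[\alpha,\alpha']\|_s \ \lesssim \ \|\alpha\|_s\,\|\alpha'\|_s\,,
\end{equation}
with constants that depend on $K$ and $s$, but not on $S$. The linearization of the curvature is
$$
  L \ \dfn \ *\,d_\nabla \,:\, \cE\to C^\infty(Q(\fm))\,.
$$
Let $L^*$ be its formal adjoint.

\begin{proposition} \label{P:corr}
Given $K$ and $s$, there are constants $\e_0,K'>0$, independent of $S$, with the following property. Suppose that $\nabla$ is $K$--bounded, that
\begin{equation} \label{E:gap}
  \|\xi\| \ \le \ K\,\|L^*\xi\| \quad\hbox{for all $\xi$ with } \ \textstyle\int_S\xi^\fc\,\tvol=0\,,
\end{equation}
and that $\|\cF(\nabla)\|_s\le\e\le\e_0$. Then there is $\alpha\in\cE$, of Sobolev class $s+1$, with $\|\alpha\|_{s+1}\le K'\e$ and $\cF(\nabla+\alpha)\in\fc\cdot\tvol$. In particular,
$$
  \hbox{$\nabla+\alpha$ is flat if and only if $\tOb(\nabla+\alpha)=0$.}
$$
For fixed $S$ and $Q$, the form $\alpha$ depends continuously on $\nabla$.
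\end{proposition}

The hypothesis \eqref{E:gap} will be verified by means of an approximate version of the K\"ahler identities of Deligne \cite{Zu}.

\begin{lemma} \label{L:kah}
There is a constant $K_0$, depending only on $D$, such that every Hodge connection on $S$ and every section $\xi$ of $Q(\fm)$ satisfy
$$
  \|d_A\xi\|^2+\|[\theta,\xi]\|^2+\|[\bar\theta,\xi]\|^2 \ \le \
  2\,\|L^*\xi\|^2+K_0\,\|\cF(\nabla)\|_{C^0}\,\|\xi\|^2\,.
$$
\end{lemma}

\noindent Proposition \ref{P:corr} and Lemma \ref{L:kah} are proved in Appendix \ref{A:pf}. The remaining, finite-dimensional, equations will be solved with the following.

\begin{remark} \label{R:brouwer}
Let $\Psi$ be a continuous map from a closed Euclidean ball of radius $\delta$ to the ambient space that moves no point by more than $\e<\delta$. Then every point $p$ of the concentric ball of radius $\delta-\e$ is of the form $\Psi(x)$, with $|x-p|\le\e$. To see this, apply Brouwer's theorem to $x\mapsto p+x-\Psi(x)$.
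\end{remark}

\subsection{Two local modifications} \label{S:mod}

Let $(r,\vartheta)$ be hyperbolic polar coordinates on $\Delta$. Fix a smooth function $\chi$ on $\bR$ equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$. For $R\ge5$, set $\chi_R=\chi(r-R)$.

\subsubsection{Cutting off}
We say that a form on $\Delta$ \emph{decays} if it and each of its covariant derivatives have hyperbolic norm $O(e^{-r})$. The area element is $\sinh r\,dr\,d\vartheta$. Therefore
\begin{equation} \label{E:tail}
  \hbox{\emph{each Sobolev norm of a decaying form over $\{r\ge R\}$ is $O(e^{-R/2})$.}}
\end{equation}
Since $1-|z|$ is comparable to $e^{-r}$, a $1$--form that is smooth on $\overline\Delta$ decays. Away from the origin, so does $d\vartheta$.

\subsubsection{Twisting}
Let $\mu\in\fc$ satisfy $\exp\mu=1$. Suppose that $\mu$ is $\nabla$--parallel on an embedded ball of radius $R+5$ in $S$. On the punctured ball replace $\nabla$ by
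$$
  \nabla+\chi_R\,\mu\,d\vartheta/2\pi\,.
$$
Where $r\le R$, this is the transform of $\nabla$ by the single-valued gauge transformation $\exp(\vartheta\mu/2\pi)$. So, after regluing $Q$ by that transformation, it extends over the center. We call the result the \emph{twist of $\nabla$ by $\mu$}. Twisting preserves boundedness, uniformly in $R$. It adds $\mu\,d\chi_R\wedge d\vartheta/2\pi$ to $F_A$. This form has Sobolev norms $O(e^{-R/2})$, and its integral is $-\mu$.

In both applications $\exp\fc$ is a torus. Then the admissible $\mu$ form a lattice in $\fc$, and this lattice meets every translate of every nonempty open cone.

\subsection{Proof of Theorem \ref{T:dense}} \label{S:pf1}

We take $H'=H$ and $\fc=\fz$.

\subsubsection*{Step 1: Reductions}
The maps $f(\varrho z)$ converge to $f$ as $\varrho\uparrow1$. So we may assume that $f$ is horizontal on $\overline\Delta$ and, after translating by $G$, that $f(0)=o$. Apply Lemma \ref{L:jets} with $k'=k+\dim\fg_{-1}$ in place of $k$. It shows that $f$ is a limit of maps, horizontal on $\overline\Delta$ and with the same $k$--jet as $f$, for which the entries of $J_{k'}$ span $\fg_{-1}$. By Lemma \ref{L:zar}, it therefore suffices to find, for every such $f$ and every $k$, period maps $\Phi_n\to f$ with $\Phi_n(0)=o$ and $J_k(\Phi_n)=J_k(f)$. Set $s=k+2$ and $y_0=J_k(f)$, and let $f_y$ be the family of Lemma \ref{L:jets}(b).

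\subsubsection*{Step 2: Balancing the degrees}
Let $h$ be horizontal on $\overline\Delta$, with $h(0)=o$. Let $\omega_h=A+\theta+\bar\theta$ be the Maurer--Cartan form of the lift of $h$ that equals $1$ at the origin and is $A$--parallel along radii. It is smooth on $\overline\Delta$ and depends continuously on $h$. Define
$$
  \nu(h) \ \dfn \ \int_\Delta[\theta,\bar\theta]^\fz \ \in \ \fz\,.
$$
Let $\gamma$ be a root of $\fg_{-1}$. For $t>0$ set $h_{\gamma,t}(z)=j_\gamma(\varrho z)$, where the disc $\{|z|<\varrho\}$ has hyperbolic area $t$. By \eqref{E:dual}, we have $\nu(h_{\gamma,t})=t\,v_\gamma$, where $v_\gamma$ is a nonzero multiple of the vector dual to $\bi\gamma|_\fz$. By \eqref{E:span}, we may choose roots $\gamma_1,\ldots,\gamma_d$ so that the vectors $v_i=v_{\gamma_i}$ form a basis of $\fz$.

Choose $\mu$ in $\nu(f)+\sum\bR_{>0}v_i$ with $\exp\mu=1$. Fix a closed ball $\mathcal B\subset(\fg_{-1})^k\times\fz$ about $(y_0,0)$, so small that for $(y,c)\in\mathcal B$ the solution $t_i=t_i(y,c)$ of
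\begin{equation} \label{E:bal}
  \nu(f_y)+\textstyle\sum_i t_iv_i \ = \ \mu+c
\end{equation}
is positive.

\subsubsection*{Step 3: Approximate solutions}
The normalizer of $T$ in $H$ has a finite subgroup that surjects onto the Weyl group of $H$ \cite{Ti}. Adjoining the $N$--torsion of $T$, for large $N$, we obtain a finite group $F\subset H$ whose invariants in $\fg$ are exactly $\fz$. Let $S_n$ be the covers of Proposition \ref{P:exp}. The flat bundle $S_n'\times_FH$, with $\theta=0$, is a flat Hodge connection on $S_n$.

Given $R$, take $n$ large, and choose $d+2$ disjoint embedded balls of radius $R+5$ in $S=S_n$, the first centered at the image of $0$. Identify each with a ball about $0$ in $\Delta$, using the covering map for the first, and trivialize the flat bundle over each. On the first ball add $\chi_R\,\omega_{f_y}$ to the connection. On the next $d$ balls add the forms $\chi_R\,\omega_{h_{\gamma_i,t_i}}$. On the last, twist by $\mu$. This defines a continuous family of Hodge connections $\nabla_{y,c}$, with $(y,c)\in\mathcal B$, on a fixed bundle.

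In what follows, all constants are independent of $R$, $n$ and $(y,c)$. The $\nabla_{y,c}$ are uniformly bounded, and $\|\theta\|=O(1)$. If $\omega$ is flat, then $\chi_R\omega$ has curvature $d\chi_R\wedge\omega+\half(\chi_R^2-\chi_R)[\omega,\omega]$. So \eqref{E:tail} gives
\begin{equation} \label{E:err1}
  \|\cF(\nabla_{y,c})\|_s \ = \ O(e^{-R/2})\,.
\end{equation}

\subsubsection*{Step 4: The spectral gap}
The orthogonal decomposition $\fm=\fz\oplus W$ is $H$--invariant, and so is preserved by $d_A$. On $\fz$--valued functions $d_A=d$, and those of mean zero satisfy the Poincar\'e inequality with constant $\lambda$. Outside the balls, $Q(W)$ is the flat bundle of an $F$--module without invariants. So Lemma \ref{L:poin} applies, provided that $n$ is large in terms of $R$. Hence $\|\xi\|\lesssim\|d_A\xi\|$ whenever $\xi^\fz$ has mean zero. For large $R$, Lemma \ref{L:kah} and \eqref{E:err1} now yield \eqref{E:gap} with a uniform constant. Proposition \ref{P:corr} provides forms $\alpha_{y,c}=a+\phi+\bar\phi$, continuous in $(y,c)$, with $\|\alpha_{y,c}\|_{s+1}=O(e^{-R/2})$.

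\subsubsection*{Step 5: The obstruction and the jet}
Projection to $\fz$ kills $[\fh,\fh]$. So $F_{A+a}^\fz=F_A^\fz+d(a^\fz)$, and on each of the first $d+1$ balls $F_A^\fz$ is the differential of a compactly supported form. Only the twist contributes to $\int_SF_{A+a}^\fz=-\mu$. By \eqref{E:curv} and \eqref{E:bal},
$$
  \tOb(\nabla_{y,c}+\alpha_{y,c}) \ = \ -\mu+\int_S[\theta+\phi,\bar\theta+\bar\phi]^\fz
  \ = \ c+O(e^{-R/2})\,.
$$
At the center of the first ball, \eqref{E:sob} gives $J_k(\nabla_{y,c}+\alpha_{y,c})=y+O(e^{-R/2})$. By Remark \ref{R:brouwer}, for every large $R$ there is a point $(y,c)$, within $O(e^{-R/2})$ of $(y_0,0)$, at which
$$
  J_k(\nabla_{y,c}+\alpha_{y,c})=y_0 \quad\hbox{and}\quad \tOb(\nabla_{y,c}+\alpha_{y,c})=0\,.
$$
This connection is flat, and defines a period map $\Phi$ on $S$ with $J_k(\Phi)=J_k(f)$. On $\{r\le R\}\subset\Delta$, the map $\Phi$ has a lift $g$ with $g(0)=1$ and $g^{-1}dg=\omega_{f_y}+\alpha_{y,c}$. As $R\to\infty$ these forms converge to $\omega_f$ uniformly on compact sets. Therefore $\Phi\to f$. \hfill\qed

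\section{Period maps with discrete monodromy} \label{S:disc}

The second main result is stated in Section \ref{S:thm2}, and reduced in Section \ref{S:lines} to a statement about Schubert lines. The infinitesimal deformations of a Schubert line are constructed in Section \ref{S:inf}, and integrated in Section \ref{S:pf2}.

\subsection{The realization theorem} \label{S:thm2}

\begin{theorem} \label{T:disc}
Let $C$ be a compact Riemann surface of genus at least two. Let $f$ be a germ at $0\in\bC$ of a horizontal immersion into $\check D$, and let $k\ge1$. There are an element $g\in G_\bC$ and a period map $\Phi$ on a finite \'etale cover of $C$ such that:
\begin{enumerate}
\item[(a)] in a suitable local coordinate, $\Phi$ has the same $k$--jet as $g\cdot f$;
\item[(b)] the monodromy of $\Phi$ is injective, with discrete and Zariski dense image.
\end{enumerate}
\end{theorem}

\begin{corollary} \label{C:disc}
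\emph{(a)} A real analytic function on the space of $k$--jets of horizontal curves in $D$ that vanishes on the jets of all period maps with faithful, discrete, Zariski dense monodromy is identically zero.

\emph{(b)} Let $D=G/H$ be any Hodge domain with $G$ simple and noncompact. There is a period map to $D$ on a compact curve with discrete, Zariski dense monodromy if and only if the IPR is bracket--generating.
\end{corollary}

\subsection{Schubert lines} \label{S:lines}

Let $\sigma$ be a simple root with $\sigma(\ttT)=1$. The disc $j_{-\sigma}$ is an open subset of a translate of a one-dimensional Schubert VHS, and all of the latter arise in this way \cite[Theorem 3.25]{Ro}. We call $j_{-\sigma}$ a \emph{Schubert line}.

\begin{proposition} \label{P:line}
For every $k$, the point $J_k(j_{-\sigma})$ has a neighborhood in $(\fg_{-1})^k$ each point of which is $J_k(\Phi)$, in a suitable coordinate, for a period map $\Phi$ on a finite \'etale cover of $C$ with $\Phi(0)=o$ and with faithful, discrete monodromy.
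\end{proposition}

\begin{lemma} \label{L:deg}
Let $f$ be a germ of a horizontal immersion into $\check D$. There is a Schubert line whose $k$--jet is a limit of $k$--jets at $o$ of germs $g\cdot f(\e z)$, with $g\in G_\bC$ and $\e>0$.
\end{lemma}

\begin{proof}
We may assume that $f(0)=o$. Let $G_0\subset G_\bC$ be the connected subgroup with Lie algebra $\fg_0$. By Borel's fixed point theorem, the closure of the $G_0$--orbit of $[f'(0)]$ in $\bP\fg_{-1}$ contains a highest weight line $\fg^{-\sigma}$. The root $\sigma$ is simple. For otherwise it is a sum of two positive roots, one of which, say $\beta$, is a root of $\fg_0$; and then $-\sigma+\beta$ is a root. Since $\exp(\bC\ttT)$ acts on $\fg_{-1}$ by arbitrary nonzero scalars, we may use $G_0$ to bring $f'(0)$ as close as we please to $e_{-\sigma}$.

Now write $f(z)=n(z)\cdot o$ with $n(z)\in\exp\fg_{<0}$. Then $n^{-1}dn=X(z)\,dz$, with $X(z)\in\fg_{-1}$ and $X(0)=f'(0)$. Passing to $\e^\ttT\cdot f(\e z)$ replaces $X(z)$ by $X(\e z)$. As $\e\to0$, these germs converge to $\exp(zf'(0))\cdot o$.
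\end{proof}

\begin{proof}[Proof of Theorem \ref{T:disc} and Corollary \ref{C:disc}]
Apply Proposition \ref{P:line} with $k'=k+\dim\fg_{-1}$. Any point sufficiently near $J_k(j_{-\sigma})$ extends to a point near $J_{k'}(j_{-\sigma})$ whose entries span $\fg_{-1}$. By Lemmas \ref{L:jets}(a) and \ref{L:zar}, every horizontal $k$--jet at $o$ near that of $j_{-\sigma}$ is realized with faithful, discrete and Zariski dense monodromy. The theorem now follows from Lemma \ref{L:deg}.

The $G$--translates of these jets form a nonempty open subset of the connected manifold $G\times_H(\fg_{-1})^k$ of horizontal $k$--jets. This proves part (a) of the corollary. The theorem gives one direction of (b). If the IPR is not bracket--generating, then by \cite[Proposition 3.10]{Ro} the Zariski closure of $\Phi(\Delta)$ is a proper subvariety of $\check D$. The monodromy preserves this subvariety, and so is not Zariski dense.
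\end{proof}

\subsection{Infinitesimal deformations of a Schubert line} \label{S:inf}

Fix $\sigma$, and write $j=j_{-\sigma}$ and $e=e_{-\sigma}$. From now on
$$
  H'=T \quad\hbox{and}\quad \fc=\ker\sigma\subset\ft\,.
$$
Let $\nabla_0=A_0+\theta_0+\bar\theta_0$ be the flat Hodge connection of $j$ on $\Delta$. It is homogeneous under $\tSU(1,1)$, and $A_0$ reduces to $T$. The form $\theta_0$ is a parallel isomorphism from the holomorphic tangent bundle of $\Delta$ to $Q(\fg^{-\sigma})$. The elements of $\fc$ are $\nabla_0$--parallel.

Let $\gamma\ne-\sigma$ be a root of $\fg_{-1}$, and let $\hat\gamma$ be the top of the $\sigma$--string through $\gamma$. Because $\sigma$ is simple, the string consists of negative roots. Therefore $\hat\gamma(\ttT)\le0$; that is,
\begin{equation} \label{E:top}
  \hbox{\emph{either $\hat\gamma=\gamma$, or $\hat\gamma=\gamma+\sigma$ is a root of $\fg_0$.}}
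\end{equation}
This is the property that makes Schubert lines flexible.

Set $l=\langle\hat\gamma,\sigma^\vee\rangle\ge0$. The curvature of the line bundle $Q(\fg^{\hat\gamma})$ is $-l/2$ times that of the tangent bundle. So it has a holomorphic section $w_\gamma$ of length $(1-|z|^2)^{l/2}$. Given a polynomial $p(z)$, define
$$
  \psi \ = \ p\,w_\gamma\,dz \quad\hbox{and}\quad \beta_{\gamma,p} \ = \ \psi+\bar\psi\,.
$$
By \eqref{E:top}, $\beta_{\gamma,p}\in\cE$. We have $d_{A_0}\psi=0$ because $\psi$ is holomorphic, $[\theta_0,\psi]=0$ by type, and $[\bar\theta_0,\psi]=0$ because $\hat\gamma$ is the top of its string. Thus
\begin{equation} \label{E:closed}
  d_{\nabla_0}\beta_{\gamma,p} \ = \ 0\,.
\end{equation}
The hyperbolic norm of $\psi$ is $O(e^{-r})$. Interior estimates for the homogeneous elliptic equation $d_{A_0}\psi=0$ on unit balls give the same bound for its covariant derivatives. So $\beta_{\gamma,p}$ decays.

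The next lemma says that these forms, together with changes of frame and coordinate, account for all first-order deformations of the jet of $j$.

\begin{lemma} \label{L:inf}
There is a real linear map $x\mapsto(\beta_x,u_x,q_x)$ on $(\fg_{-1})^k$, with $\beta_x$ a sum of forms $\beta_{\gamma,p}$, with $u_x\in\fh$, and with $q_x$ a polynomial vanishing at $0$, that has the following property. Let $J^x_k$ denote $\tAd(\exp u_x)\,J_k$, computed in the coordinate $\zeta$ defined by $z=\zeta+q_x(\zeta)$. Then
$$
  J_k^x(\nabla_0+\beta_x) \ = \ J_k(j)+x+O(|x|^2)\,.
$$
\end{lemma}

\begin{proof}
The left-hand side is a smooth function of $(\beta,u,q)$, and it suffices to show that its derivative at the origin is surjective. For this we exhibit, for each $0\le m<k$ and each root $\gamma$ of $\fg_{-1}$, variations that leave the entries before the $m$--th unchanged, and change the $m$--th by an arbitrary element of $\fg^\gamma$. Let $b\in\bC$.

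If $\gamma=-\sigma$, take $q=b\zeta^{m+1}$. By \eqref{E:tri}, the $m$--th entry changes by $(m+1)!\,be$.

If $\hat\gamma=\gamma$, take $\beta_{\gamma,p}$ with $p=bz^m$. This adds $p\,w_\gamma$ to $\theta_z$, and the $m$--th entry changes by $m!\,b\,w_\gamma(0)$.

If $\hat\gamma=\gamma+\sigma$ and $m\ge1$, take $\beta_{\gamma,p}$ with $p=bz^{m-1}$. This adds $\tad(p\,w_\gamma)$ to $D_z$. The variation of $D_z^i\theta_z$ is $\sum_{a<i}D_z^a[p\,w_\gamma,D_z^{i-1-a}\theta_z]$. At the origin it vanishes for $i<m$, and equals $(m-1)!\,b\,[w_\gamma(0),e]$ for $i=m$. The bracket is a nonzero element of $\fg^\gamma$.

If $\hat\gamma=\gamma+\sigma$ and $m=0$, take $u=bw_\gamma(0)+\overline{bw_\gamma(0)}$. Since $-\hat\gamma-\sigma$ is neither a root nor zero, the entry changes by $[u,e]=b\,[w_\gamma(0),e]$.
\end{proof}

\subsection{Proof of Proposition \ref{P:line}} \label{S:pf2}

Set $s=k+2$. The argument is parallel to that of Section \ref{S:pf1}. The new point is that the degrees must now be balanced by a perturbation that is uniformly small, which we achieve by spreading it over many balls.

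\subsubsection*{Step 1: Balancing the degrees}
By \eqref{E:dual}, the vector
$$
  v_\gamma \ \dfn \ \half\int_\Delta[\beta_{\gamma,1},\beta_{\gamma,1}]^\fc
$$
is a nonzero multiple of the vector dual to $\bi\hat\gamma|_\fc=\bi\gamma|_\fc$. By \eqref{E:span}, we may choose roots $\gamma_1,\ldots,\gamma_d\ne-\sigma$ of $\fg_{-1}$ so that the vectors $v_i=v_{\gamma_i}$ form a basis of $\fc$. Fix $\mu\in\sum\bR_{>0}v_i$ with $\exp\mu=1$. For small $c\in\fc$, define $t_i=t_i(c)>0$ by
\begin{equation} \label{E:bal2}
  \textstyle\sum_it_iv_i \ = \ \mu+c\,.
\end{equation}

\subsubsection*{Step 2: Approximate solutions}
No root other than $\pm\sigma$ vanishes on $\fc$. So there is a finite group $F\subset\exp\fc$ on which no root other than $\pm\sigma$ is trivial. Let $S_n=\Pi_n\backslash\Delta$ be the covers of Proposition \ref{P:exp}. A square root of the canonical bundle of $S_n$ lifts $\Pi_n$ to $\tSU(1,1)$. The product of the commuting homomorphisms $\Pi_n\to\tSU(1,1)\to G$ and $\Pi_n\to F$ makes $j$ a period map on $S_n$. Its Hodge connection has structure group $T$, and is isomorphic to $\nabla_0$ on every embedded ball.

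Let $\delta>0$ be small. Choose an integer $M\ge\delta^{-4}$, then $R$ with $e^{-R/2}\le\delta^2$, and then $n$ large. Below, all constants are independent of these choices. Take $dM+2$ disjoint embedded balls of radius $R+5$ in $S=S_n$, the first centered at the image of $0$. Twist by $\mu$ on the last ball, and call the result $\nabla_1=A_1+\theta_0+\bar\theta_0$. Since $\sigma(\mu)=0$, the form $\theta_0$ is $A_1$--parallel. The elements of $\fc$ are $\nabla_1$--parallel.

Let $(x,c)$ range over the closed ball of radius $\delta$ about the origin of $(\fg_{-1})^k\times\fc$. Define $\beta\in\cE$ to be $\chi_R\beta_x$ on the first ball, and, for each $i$, to be
$$
  (t_i/M)^{1/2}\,\chi_R\,\beta_{\gamma_i,1}
$$
on $M$ of the remaining balls. Elsewhere $\beta=0$. Then $\nabla_1+\beta$ is uniformly bounded, and
\begin{equation} \label{E:beta}
  \|\beta\|=O(1)\,,\qquad \|\beta\|_{C^0}=O(\delta)\,.
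\end{equation}
Squared Sobolev norms add over disjoint balls. So \eqref{E:tail} and \eqref{E:closed} give $\|d_{\nabla_1}\beta\|_s=O(e^{-R/2})$, while $\|[\beta,\beta]\|_s=O(\delta^2+M^{-1/2})$. By \eqref{E:exp}, both $\|\cF(\nabla_1)\|_s$ and $\|\cF(\nabla_1+\beta)\|_s$ are $O(\delta^2)$.

\subsubsection*{Step 3: The spectral gap}
Decompose $\fm=\fc\oplus W\oplus W'$ orthogonally, where $\fc\oplus W$ is the centralizer of $\fg^\sigma\oplus\fg^{-\sigma}$ in $\fm$. The decomposition is $T$--invariant, and so is preserved by $d_{A_1}$. Let $\xi$ be a section of $Q(\fm)$ for which $\xi^\fc$ has mean zero. The component $\xi^\fc$ satisfies the Poincar\'e inequality. The invariants of $F$ in $\fg_\bC$ are $\ft_\bC\oplus\fg^\sigma\oplus\fg^{-\sigma}$, so $W$ has none. Moreover $\tSU(1,1)$ acts trivially on $W$. Hence $Q(W)$ is the flat bundle $S_n'\times_FW$ outside the last ball, and Lemma \ref{L:poin} applies to it. Finally, since $\theta_0$ has constant nonzero length, the $W'$--component of $\xi$ is bounded pointwise by a constant times $|[\theta_0,\xi]|+|[\bar\theta_0,\xi]|$.

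For small $\delta$, Lemma \ref{L:kah} now gives \eqref{E:gap} for $\nabla_1$. Adding $\beta$ changes $L^*$ by an operator of norm $O(\delta)$, so \eqref{E:gap} also holds for $\nabla_1+\beta$. Proposition \ref{P:corr} provides $\alpha$, continuous in $(x,c)$, with $\|\alpha\|_{s+1}=O(\delta^2)$. Set $\nabla=\nabla_1+\beta+\alpha$.

\subsubsection*{Step 4: The obstruction and the jet}
Because $\fc$ is $\nabla_1$--parallel, the linear term of \eqref{E:exp} does not contribute to $\tOb$. By \eqref{E:tail}, \eqref{E:bal2} and \eqref{E:beta},
$$
  \tOb(\nabla) \ = \ -\mu+\half\int_S[\beta+\alpha,\beta+\alpha]^\fc \ = \ c+O(\delta^2)\,.
$$
By Lemma \ref{L:inf} and \eqref{E:sob}, we have $J_k^x(\nabla)=J_k(j)+x+O(\delta^2)$ at the center of the first ball. Let $\delta$ be small, and let $y$ be any point within $\delta/2$ of $J_k(j)$. Remark \ref{R:brouwer} provides $(x,c)$ with $\tOb(\nabla)=0$ and $J_k^x(\nabla)=y$. The connection $\nabla$ is then flat. Absorbing $\exp u_x$ into the choice of frame, we obtain a period map with $\Phi(0)=o$ and $J_k(\Phi)=y$ in the coordinate $\zeta$.

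\subsubsection*{Step 5: Discreteness}
We use the standard invariant cone argument. Along a unit speed geodesic of $S$ with velocity $v$, trivialize $Q(\fg)$ by an $A_1$--parallel orthonormal frame. The $\nabla$--parallel sections solve
$$
  \dot w \ = \ (X+E(t))\,w\,,\qquad X=-\tad\big((\theta_0+\bar\theta_0)(v)\big)\,,
$$
where $E(t)$, which comes from $\beta+\alpha$, has operator norm $|E(t)|=O(\delta)$. The operator $X$ is constant, symmetric, traceless and nonzero. Its spectrum does not depend on the geodesic. Let $b$ be its least positive eigenvalue, and take $\delta$ so small that $|E|\le b/4$.

Write $w=w_++w_-$, where $w_+$ is the projection to the sum of the positive eigenspaces, and set $q=|w_+|^2-|w_-|^2$. So long as $q>0$,
$$
  \dot q \ \ge \ 2b\,|w_+|^2-2|E|\,|w|^2 \ \ge \ (2b-4|E|)\,|w_+|^2 \ \ge \ b\,q\,.
$$
Starting from $w=w_+$, we conclude that parallel transport along any geodesic of length $\ell$ has norm at least $e^{b\ell/2}$. Applied to the geodesic loops at the image of $0$, this gives
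$$
  |\tAd\,\rho(h)| \ \ge \ \exp\big(\tfrac b2\,\mathrm{dist}(0,h\cdot0)\big)
  \quad\hbox{for all}\quad h\in\Pi_n\,.
$$
So only finitely many elements of $\Pi_n$ map into any compact subset of $G$. Hence $\rho$ has discrete image and finite kernel. The kernel is trivial because $\Pi_n$ is torsion-free. \hfill\qed

\appendix
\section{Examples} \label{A:egs}

\begin{example}
Let $D$ be a component of the period domain for Hodge numbers $(h^{n,0},\ldots,h^{0,n})$, with $n\ge1$ and every $h^{p,q}>0$. Then \eqref{E:gen} holds. By Theorem \ref{T:disc}, every compact curve of genus at least two has a finite \'etale cover carrying a polarized real VHS with these Hodge numbers whose monodromy is faithful, discrete, and Zariski dense in the symplectic or special orthogonal group.
\end{example}

\begin{example}
Let $D=\Delta$, so that the IPR is vacuous. Theorem \ref{T:dense} says that every holomorphic self-map of the disc is a limit of developing maps of branched hyperbolic structures on \'etale covers of $C$. On the other hand, suppose that the monodromy of a period map on $S$ is faithful with discrete image $\Gamma$. Then $S\to\Gamma\backslash\Delta$ is a holomorphic homotopy equivalence, hence an isomorphism, and $\Phi$ is a M\"obius transformation. So one cannot ask for faithful, discrete monodromy in Theorem \ref{T:dense}, and the choice of coordinate in Theorem \ref{T:disc} cannot be omitted.
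\end{example}

\begin{example} \label{eg:dim2}
Theorem \ref{T:dense} fails for the surface $C\times C$, already when $D=\Delta$. A subgroup of finite index in $\Pi\times\Pi$ contains a product $\Pi_1\times\Pi_2$ of finite index. Suppose that an equivariant holomorphic map $\Phi:\Delta^2\to\Delta$ depends on the first variable. By Lemma \ref{L:zar}, $\rho(\Pi_1)$ is Zariski dense. Then $\rho(\Pi_2)$ is central, and by the maximum principle $\Phi$ does not depend on the second variable. Thus $(z_1+z_2)/2$ is not a limit of period maps on \'etale covers of $C\times C$.
\end{example}

\section{Proofs of Proposition \ref{P:corr} and Lemma \ref{L:kah}} \label{A:pf}

\begin{proof}[Proof of Proposition \ref{P:corr}]
All implied constants depend only on $D$, $K$ and $s$. The principal part of $L$ is $a+\phi+\bar\phi\mapsto *(da+\bar\partial\phi+\partial\bar\phi)$. So the principal part of $LL^*$ is a positive multiple of the Laplacian on each of the two summands $\fh$ and $\fm\cap\fh^\perp$. Summing interior elliptic estimates over a cover of $S$ by balls, of bounded multiplicity, we obtain
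\begin{equation} \label{E:ell}
  \|\xi\|_{s+2} \ \lesssim \ \|LL^*\xi\|_s+\|\xi\|\,.
\end{equation}

By G\aa rding's inequality and \eqref{E:gap}, the form $\|L^*\xi\|^2$ is coercive on the sections of Sobolev class $1$ that are $L^2$--orthogonal to $\fc$. So, given a section $\eta$ of $Q(\fm)$ of class $s$, the Lax--Milgram lemma and elliptic regularity provide a unique $\xi\perp\fc$, of class $s+2$, with
$$
  LL^*\xi \ = \ \eta+c \quad\hbox{for some } c\in\fc\,.
$$
Pairing with $\xi$ gives $\|L^*\xi\|^2\le\|\eta\|\,\|\xi\|$. By \eqref{E:gap}, both $\|L^*\xi\|$ and $\|\xi\|$ are $\lesssim\|\eta\|$. Since $c$ is constant in the local trivializations, $\|c\|_s$ and $\|L^*c\|$ are $\lesssim\|c\|$. Pairing with $c$ therefore gives $\|c\|\lesssim\|\eta\|$. By \eqref{E:ell}, the linear operator $\mathcal R\eta=L^*\xi$ satisfies
$$
  \|\mathcal R\eta\|_{s+1} \ \lesssim \ \|\eta\|_s
  \quad\hbox{and}\quad L\mathcal R\eta-\eta \ \in \ \fc\,.
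$$

By \eqref{E:sob}, for suitable $K'$ and $\e_0$ the map
$$
  \alpha \ \mapsto \ -\mathcal R*\big(\cF(\nabla)+\half[\alpha,\alpha]\big)
$$
is a contraction, with constant $\half$, of the ball $\|\alpha\|_{s+1}\le K'\e$. By \eqref{E:exp}, its fixed point satisfies $*\cF(\nabla+\alpha)\in\fc$. For fixed $S$ and $Q$, the operator $\mathcal R$ depends continuously on $\nabla$. Hence so do the iterates of $0$, and so does their uniform limit $\alpha$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{L:kah}]
Assign to a $\fg_\ell$--valued $1$--form the degree $\ell+1$ if it is of type $(1,0)$, and the degree $\ell$ if it is of type $(0,1)$. Write $\beta^p$ for the component of degree $p$ of a $\fg_\bC$--valued $1$--form $\beta$. Conjugation exchanges the degrees $p$ and $1-p$, and $\cE$ consists of the forms $\beta^1+\overline{\beta^1}$. By \eqref{E:pol},
\begin{equation} \label{E:HR}
  \bi\int_SB(\beta\wedge\bar\gamma) \ = \ \sum_p(-1)^p\,(\beta^p,\gamma^p)_{L^2}
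\end{equation}
for any two such forms $\beta$ and $\gamma$. Split $\nabla=D'+D''$, with $D'=\partial_A+\tad\,\bar\theta$ and $D''=\bar\partial_A+\tad\,\theta$. If $\zeta$ is a section of $Q(\fg_\ell)$, then $D'\zeta$ has degree $\ell+1$ and $D''\zeta$ has degree $\ell$.

Write $\xi=\eta+u+\bar\eta$, with $\eta$ a section of $Q(\fg_1)$ and $u$ a section of $Q(\fh)$. Set
$$
  \gamma \ = \ (\nabla\xi)^1 \ = \ D''\eta+D'u\,.
$$
Let $\approx$ denote equality up to $O(\|\cF(\nabla)\|_{C^0}\|\xi\|^2)$. For any section $\zeta$ of $Q(\fg_\bC)$, Stokes' theorem gives $\int B(\nabla\zeta\wedge\nabla\bar\zeta)=-\int B(\zeta,[\cF(\nabla),\bar\zeta])$. Taking $\zeta=\eta$, $u$ and $\eta+u$ in turn, and using \eqref{E:HR}, we obtain
$$
  \|D'\eta\|^2\approx\|D''\eta\|^2\,,\qquad
  \|D'u\|^2\approx\|D''u\|^2\,,\qquad
  \|D'\eta\|^2+\|D''u\|^2\approx\|\gamma\|^2\,.
$$
Let $\mathcal D(\xi)$ be the left-hand side of the inequality in the lemma. Then
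\begin{equation} \label{E:D}
  \mathcal D(\xi) \ = \ 2\|\nabla\eta\|^2+\|\nabla u\|^2 \ \le \
  2\big(\|\nabla\eta\|^2+\|\nabla u\|^2\big) \ \approx \ 4\|\gamma\|^2\,.
\end{equation}

Now set $\alpha=\bi\gamma+\overline{\bi\gamma}\in\cE$ and $\xi'=\eta-u+\bar\eta$. By \eqref{E:pol}, Stokes' theorem and \eqref{E:HR},
$$
  (L\alpha,\xi')_{L^2} \ = \ \int_SB(d_\nabla\alpha,\xi) \ = \ \int_SB(\alpha\wedge\nabla\xi)
  \ = \ -2\|\gamma\|^2\,.
$$
Since $\|\alpha\|^2=2\|\gamma\|^2$, it follows that $2\|\gamma\|^2\le\|L^*\xi'\|^2$. The involution $\xi\mapsto\xi'$ preserves both $\mathcal D$ and the norm. So \eqref{E:D} yields the lemma.
\end{proof}

\end{document}
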